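\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\re}{Re}
\def\d{\partial}
\def\dbar{\bar\partial}
\def\ep{\varepsilon}
\def\om{\omega}
\def\ho{\hat\omega}
\def\bP{{\mathbb P}}
\def\bC{{\mathbb C}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}

\title[Compactness of cscK metrics]
{Conic metrics with bounded scalar curvature:\\
compactness and quasi-projective limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a compactness theorem, in every dimension, for polarised K\"ahler
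metrics with bounded scalar curvature, smooth or conic. No bound on the Ricci
curvature, the entropy or the Sobolev constant is assumed, and the complex
structure and the cone angles may vary. Up to arbitrarily small volume, the
non-collapsed part of any such sequence subconverges to a union of
quasi-projective manifolds. For constant scalar curvature metrics the
convergence is smooth. The zero order estimate comes from a global maximum
principle of Alexandrov type, which replaces the entropy bound in the
framework of Chen--Cheng.
\end{abstract}

\maketitle

\section{Introduction}

Chen--Cheng \cite{CC1,CC2} showed that a K\"ahler metric in a fixed class is
controlled by its entropy and its scalar curvature. Li--Wang--Zheng \cite{LWZ}
obtained such estimates for constant scalar curvature K\"ahler (cscK) metrics
with cone singularities along normal crossing divisors, as a step towards the
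Yau--Tian--Donaldson conjecture for klt pairs. The existence theory on klt
varieties has since been developed in \cite{PTT,BJT,PT,Liu}, and it is related
to K-stability in \cite{FHX}.

We study the complementary problem of how cscK metrics degenerate, when the
complex structure varies and no entropy bound is available. For
K\"ahler--Einstein metrics one knows that non-collapsed limits are algebraic,
and that the convergence is smooth outside a small set
\cite{ChCo,DS,Ti2,SSW}. That theory rests on a lower bound for the Ricci
curvature \cite{LS}. For cscK metrics, the theorems of Anderson,
Tian--Viaclovsky and Chen--Weber \cite{An,TV,CW} assume non-collapsing and an
$L^n$ bound on the curvature tensor. The latter is a cohomological condition
only in complex dimension $n=2$, where polarised limits are studied by
Zhang--Zhou \cite{ZZ}. We use none of these curvature bounds.

Let $(X,D)$ be a log smooth klt pair of dimension $n\ge2$, with
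$D=\sum_k(1-\beta_k)D_k$ and $0<\beta_k<1$. The case $D=0$ is allowed. Put
$Y=X\setminus\Supp D$. Denote by $\cK(n,A)$ the collection of all
$(X,D,L,\om)$, where $L$ is an ample line bundle, $\om\in2\pi c_1(L)$ is a
conic K\"ahler metric on $(X,D)$ with scalar curvature $R$, and
\[
L^n+|K_X\cdot L^{n-1}|+\sum_kD_k\cdot L^{n-1}+\sup_Y|R|\le A .
\]
For cscK metrics this is just a bound on intersection numbers. The angles are
arbitrary.

Given a sequence in $\cK(n,A)$, let $H_j$ be the heat kernel of $(Y_j,\om_j)$.
We call a sequence of Borel sets $E_j\subset Y_j$ \emph{non-collapsed} if
\begin{equation}\label{nc}
\limsup_j\ \sup_{x\in E_j}H_j(x,x,s)<\infty\qquad\text{for every }s>0 .
\end{equation}
This holds under any uniform Sobolev inequality. When the Ricci curvature is
bounded below, it is equivalent by the Li--Yau estimate to a lower bound on the
volumes of the unit balls centred in $E_j$.

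\begin{theorem}\label{main}
Let $(X_j,D_j,L_j,\om_j)$ be a sequence in $\cK(n,A)$. After passing to a
subsequence, there are a possibly empty K\"ahler manifold $(U,\om_\infty)$ and
holomorphic open embeddings $\iota_j$ into $Y_j$, defined on open sets
exhausting $U$, with the following properties.
\begin{enumerate}
\item[(i)] \emph{Algebraicity.} The manifold $U$ has at most countably many
components. Each of them is a smooth quasi-projective variety, has finite
volume, and is parabolic.
\item[(ii)] \emph{Convergence.} We have $\iota_j^*\om_j\to\om_\infty$ in
$C^{1,\alpha}_{loc}$ and weakly in $W^{2,p}_{loc}$, for all $\alpha<1$ and
$p<\infty$. If the $\om_j$ are cscK or extremal, the convergence is in
$C^\infty_{loc}$.
\item[(iii)] \emph{No loss of non-collapsed volume.} For every non-collapsed
sequence $E_j$ and every $\ep>0$ there is a compact $K\subset U$ with
\[
\limsup_j\Vol\big(E_j\setminus\iota_j(K)\big)\le\ep .
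\]
Conversely, $\iota_j(K)$ is non-collapsed for every compact $K\subset U$.
\item[(iv)] \emph{Partial $C^0$-estimate.} For every compact $K\subset U$ there
are $c,k_0>0$ such that, for $k\ge k_0$ and $j$ large, the Bergman density of
$kL_j$ is at least $ck^n$ on $\iota_j(K)$. For each such $k$, the Kodaira maps
given by $L^2$-orthonormal bases subconverge to an embedding of $K$ in
projective space.
\end{enumerate}
\end{theorem}

Here \emph{parabolic} means that there are compactly supported Lipschitz
functions which tend to $1$ locally uniformly and whose Dirichlet energies tend
to zero. Without collapsing, we obtain a birational version of the theorem of
Donaldson--Sun \cite{DS}.

\begin{corollary}\label{cor-sob}
Suppose in addition that, for some fixed $q>1$,
\begin{equation}\label{sob}
\|u-\bar u\|_{L^{2q}(\om_j^n)}\le A\,\|\d u\|_{L^2(\om_j)}
\end{equation}
for all functions $u$ of finite energy, where $\bar u$ is the average. Then $U$
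is connected and $\Vol(U)=\lim_j\Vol(X_j)$. A subsequence of $(X_j,\om_j)$ has
a compact Gromov--Hausdorff limit, and the quasi-projective manifold $U$ embeds
in it, locally isometrically, as an open dense subset of full measure.
\end{corollary}

The analytic core is a version of the estimates of \cite{CC1,LWZ} without the
entropy bound. It may be seen as a higher dimensional analogue of the
alternative of Brezis--Merle \cite{BM}. Let $\theta$ be the Fubini--Study form
of $\bP^N$. Consider log smooth klt pairs $(X_j,D_j)$ of dimension $n$ in
$\bP^N$, with conic metrics $\om_j$, such that
\begin{equation}\label{P}
\begin{gathered}
\deg X_j+\sum_k\deg D_{j,k}\le A,\qquad
|R(\om_j)|\le A(1+\tr_{\om_j}\theta),\\
A[\om_j]-[\theta]\ \text{ and }\ A[\theta]-[\om_j]\ \text{ are K\"ahler classes on }X_j .
\end{gathered}
\end{equation}
This includes twisted cscK metrics with a bounded twisting form.

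\begin{theorem}[see Theorem \ref{alt}]\label{intro-alt}
Assume \eqref{P}. Suppose that the cycles $X_j$ converge, and let $W$ be a
component of the limit of multiplicity one. After passing to a subsequence, one
of the following holds on a non-empty Zariski open subset of $W$:
\begin{enumerate}
\item[(a)] the densities $\om_j^n/\theta^n$ tend to zero locally in measure;
\item[(b)] the metrics $\om_j$ converge to a K\"ahler metric, as in
Theorem \ref{main}(ii).
\end{enumerate}
\end{theorem}

Here $W$ is identified locally with a part of $X_j$ by a linear projection.
Case (a) does occur, for instance for the pull-backs of $\theta$ by a divergent
sequence of automorphisms of $\bP^n$. For stable degenerations it does not, and
then no assumption on collapsing is needed.

\begin{corollary}\label{cor-stable}
Let $\mathcal X$ be a stable family over the disc, with smooth canonically
polarised fibres $X_t$ for $t\ne0$ and semi-log canonical central fibre $X_0$.
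Let $t_j\to0$ with $t_j\neq0$, and let $(X_{t_j},0,L_j,\om_j)\in\cK(n,A)$ be
cscK, for arbitrary polarisations $L_j$. Then a subsequence of $\om_j$
converges smoothly to a cscK metric on a dense Zariski open subset of $X_0$.
\end{corollary}

Compared with \cite{CC1,LWZ}, the first difficulty is that a function with
$\Delta u\ge-B$ satisfies no mean value inequality. We show in
Theorem \ref{mp} that it can nevertheless be touched from above, up to a
bounded error and on almost all of the volume, by minus a
quasi-plurisubharmonic function. By Siu's theorem, the loss caused by this
function is serious only along an algebraic subset.

The second difficulty is to find a projective embedding in which a given
non-collapsed region is visible. For this we use the twisted K\"ahler--Einstein
metric defined by $\ho+t\Ric\ho=\om$, as in the continuity method of
La Nave--Tian \cite{LT}. Its Ricci curvature is bounded below, and the bound on
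$R$ makes its volume form close to $\om^n$. Hence the results of
Cheeger--Colding and Liu--Sz\'ekelyhidi apply to $\ho$.

We make no claim about the geometry of the collapsed part. In
Corollary \ref{cor-sob} we do not prove that the whole limit space is
homeomorphic to a projective variety, nor that the partial $C^0$-estimate holds
at its singular points.

\section{Preliminary}

We write $dd^c=\sqrt{-1}\d\dbar$, $\Delta=\tr_\om dd^c$, $R=\tr_\om\Ric\om$ and
$dV=\om^n$. Norms and volumes refer to $\om$ unless another metric is
indicated. We often omit the index $j$. The constants $c,C>0$ never depend
on $j$.

\subsection{Conic metrics}
A conic K\"ahler metric on $(X,D)$ is a positive current with continuous local
potentials, which is a smooth K\"ahler metric on $Y$ and is quasi-isometric
near $\Supp D=\{z_1\cdots z_d=0\}$ to
\[
\sum_{k\le d}|z_k|^{2\beta_k-2}\sqrt{-1}\,dz_k\wedge d\bar z_k
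+\sum_{k>d}\sqrt{-1}\,dz_k\wedge d\bar z_k .
\]
No uniformity of the quasi-isometry constants is required.

The usual logarithmic cut-off functions show that $(Y,\om)$ is parabolic; see
\cite[Section 5]{LWZ}. By Caccioppoli's inequality, bounded subharmonic
functions on $Y$ are therefore constant. Also, Lipschitz functions on $X$ lie
in the form domain of the Friedrichs extension of $\Delta$, which we use to
define the heat kernel.

We will use Richberg's theorem in the following form. If $\psi\in C^0(X)$ and
$\om+dd^c\psi\ge0$, then $\psi$ is a uniform limit of functions $\psi'$ for
which $\om+dd^c\psi'$ is a smooth K\"ahler form on $X$.

\subsection{Background metrics}
From here to the end of Section \ref{sec-lap} we assume \eqref{P}. Put
\[
F=\log(\om^n/\theta^n),\qquad \tau=\tr_\om\theta .
\]
By the Gauss equation, $\theta|_X$ has bisectional curvature at most $2$, and
\begin{equation}\label{ric}
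\Ric\theta\le(n+1)\theta,\qquad \Ric\om=\Ric\theta-dd^cF\quad\text{on }Y .
\end{equation}

A smooth subvariety of degree $d$ is cut out, as a scheme, by forms of degree
$d$ \cite{Mu}. Apply this to each $D_k$, and to $X$ together with the
adjunction formula. It follows that $A'\mathcal O(1)-K_X-D$ is ample for a
constant $A'=A'(N,A)$. Hence we can choose $u_1\in C^0(X)\cap C^\infty(Y)$, and
a function $u_2$ which differs from $\sum_k(1-\beta_k)\log|s_k|^2$ by a smooth
function, such that
\begin{equation}\label{u12}
A\om-\theta+dd^cu_1\ge0,\qquad A'\theta+\Ric\theta+dd^cu_2\ge0
\end{equation}
as currents on $X$. Here $s_k$ is a defining section of $D_k$. For each $j$,
the function $F+u_2$ is bounded, $-F$ is bounded above, and $\tau$ is bounded.
We have no uniform bound for any of these functions, nor for $u_1$.

\subsection{Limits of the complex structures}

\begin{lemma}\label{cover}
After passing to a subsequence, there are a linear projection $\pi$ to $\bP^n$,
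a hypersurface $Z\subset\bP^n$, and a finite unramified covering
$\Omega\to\bP^n\setminus Z$, with the following properties.
\begin{enumerate}
\item The map $\pi$ is finite on $X_j$ and on the limit set $X_\infty$. Also
$\pi^*\theta_0\le C\theta$ on $X_j$, where $\theta_0$ is the Fubini--Study form
of $\bP^n$.
\item Over open sets exhausting $\bP^n\setminus Z$, there are isomorphisms of
coverings $\iota_j$ from $\Omega$ to $X_j$, with images in $Y_j$.
\item The forms $\iota_j^*\theta$ converge smoothly to a K\"ahler form on
$\Omega$.
\end{enumerate}
Every component of $\Omega$ is a smooth affine variety.
\end{lemma}

\begin{proof}
We may assume that the cycles $X_j$ converge in the Chow variety. Choose the
centre of $\pi$ disjoint from $X_\infty$. This gives (1).

The ramification divisor belongs to $|K_{X_j}+\mathcal O(n+1)|$, so it has
bounded degree. Thus the branch locus and $\pi(\Supp D_j)$ lie in hypersurfaces
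of bounded degree, which subconverge to a hypersurface $Z=\{P=0\}$. The sets
$\{|P|>s\}$, with $s$ a small regular value, have finitely generated
fundamental groups. Each of them has only finitely many coverings of a given
degree, and a diagonal argument gives $\Omega$ and (2).

The complement of the centre in $\bP^N$ is a vector bundle over $\bP^n$.
Locally, the maps $\iota_j$ are uniformly bounded holomorphic sections of this
bundle. They subconverge to an immersion, which proves (3). The last assertion
is the Riemann existence theorem of Grauert--Remmert.
\end{proof}

We identify compact subsets of $\Omega$ with their images under $\iota_j$, and
we fix a connected component $\Omega_0$. It remains connected when $Z$ is
enlarged.

\subsection{Admissible weights}

\begin{defn}
A sequence $v_j\in L^1(X_j)\cap C^\infty(Y_j)$ is \emph{admissible} if
\begin{enumerate}
\item $dd^cv_j=T_j-S_j$, where $T_j,S_j$ are closed positive currents with
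$\int_{X_j}(T_j+S_j)\wedge\theta^{n-1}\le C$;
\item $v_j\ge-C$ on a set of $\theta$-volume at least $c$, contained in a fixed
compact subset of $\Omega_0$.
\end{enumerate}
\end{defn}

Masses are cohomological. So \eqref{P}, \eqref{ric} and \eqref{u12} show that
$u_1$ and $u_2$ satisfy condition (1). So does any $w$ with
$C\om+dd^cw\ge0$.

\begin{lemma}\label{adm}
Let $v_j$ be admissible and $p<\infty$. After passing to a subsequence and
enlarging $Z$, the functions $e^{-v_j}$ are bounded in
$L^p_{loc}(\Omega_0,\theta^n)$.
\end{lemma}

\begin{proof}
Let $V\Subset\Omega_0$ be any connected smooth domain containing the sets in
(2), and let $m_j$ be a median of $v_j$ on $V$. Let $v_{j,M}$ be the truncation
of $v_j-m_j$ at the levels $\pm M$. The measure $\Delta_\theta v_j$ has bounded
total variation on the closed manifold $X_j$. Testing it against $v_{j,M}$,
after smoothing by the heat flow, gives
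\[
\int_{X_j}|\d v_{j,M}|_\theta^2\,\theta^n\le CM .
\]
By the Sobolev--Poincar\'e inequality on $V$, the set
$V\cap\{|v_j-m_j|>M\}$ has $\theta$-volume at most $CM^{-n/(n-1)}$. Hence
$v_j-m_j$ is bounded in $L^1(V)$, and (2) gives $m_j\ge-C$.

Write $\pi_*T_j=c_j\theta_0+dd^c\psi_j$ on $\bP^n$, with $\sup\psi_j=0$. The
numbers $c_j$ are bounded, so we may assume that $\psi_j\to\psi$ in $L^1$. On
$V$ we have $T_j\le\pi^*\pi_*T_j$, and therefore
\[
dd^c\big(\pi^*\psi_j-(v_j-m_j)\big)\ge-C\theta .
\]
The function in parentheses is bounded in $L^1(V)$, so it is locally bounded
above. As $V$ was arbitrary, $v_j\ge\pi^*\psi_j-C$ on each compact subset of
$\Omega_0$.

By Siu's theorem \cite{Siu}, the set where the Lelong number of $\psi$ is at
least a given $\nu>0$ is a proper algebraic subset. Enlarge $Z$ to contain it.
If $\nu$ is small in terms of $p$, then $e^{-2p\psi}$ is locally integrable
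outside $Z$ by Skoda's theorem. The semicontinuity theorem of
Demailly--Koll\'ar \cite{DK} then gives $e^{-p\psi_j}\to e^{-p\psi}$ in
$L^1_{loc}(\bP^n\setminus Z)$.
\end{proof}

\section{A global maximum principle of Alexandrov type}

Alexandrov's principle bounds the size of a contact set from below by the
arithmetic-geometric mean inequality. The next result is a global K\"ahler
version. It is inspired by the auxiliary equation of \cite{CC1}, by Berman's
approximation of envelopes \cite{Be}, and by the mass estimates for envelopes
in \cite{DDL}. The important point is that its constant does not depend on
$(X,D,\om)$.

\begin{theorem}\label{mp}
Let $\om$ be a conic metric on a compact K\"ahler pair $(X,D)$. Suppose that
$u\in C^\infty(Y)$ is bounded above and $\Delta u\ge-B$, with $B>0$. For every
$\delta>0$ there are $w\in C^0(X)\cap C^\infty(Y)$ and $C=C(B,\delta)$ such
that
\[
C\om+dd^cw\ge0,\qquad u+w\le0,\qquad \Vol\{u+w<-C\}\le\delta\Vol(X).
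\]
\end{theorem}

\begin{proof}
Suppose first that $u$ is bounded. Define $\ep>0$ by $e^{\ep B}=1+\delta/4$.
The measure $\om^n$ has a density in $L^p$ for some $p>1$. By \cite{Ko,EGZ}
there is a continuous $\om$-plurisubharmonic solution of
\[
(\om+dd^c\psi)^n=e^{\psi+\ep u}\om^n .
\]
Put $g=\psi+\ep u$. The arithmetic-geometric mean inequality, which holds for
bounded potentials by \cite{Di}, gives on $Y$, in the sense of distributions,
\[
\Delta g\ge n(e^{g/n}-1)-\ep B\ge g-\ep B .
\]
Thus $(g-\ep B)_+$ is bounded and subharmonic, hence constant. By the same
inequality the constant is zero, so $g\le\ep B$. On the other hand,
\[
\int_Y(e^{\ep B}-e^g)\,dV=\frac\delta4\Vol(X).
\]
The integrand is non-negative, and it is at least $1/2$ where $g<-1$. Therefore
$\Vol\{g<-1\}\le\frac\delta2\Vol(X)$. Choose a Richberg approximation with
$\psi-1\le\psi'\le\psi$, and put $w=\ep^{-1}\psi'-B$. Then $u+w\le0$, and
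$u+w\ge-2\ep^{-1}-B$ on $\{g\ge-1\}$.

In general, choose $M$ with $\Vol\{u<-M\}\le\frac\delta2\Vol(X)$. Apply the
first case to $u'=\log(e^u+e^{-M})$. This function is bounded and satisfies
$\Delta u'\ge-B$ and $u\le u'$. Moreover $u'\le u+1$ on $\{u\ge-M\}$.
\end{proof}

\section{The volume estimate}

We call $\Omega_0$ \emph{non-degenerate} if $e^{F_j}$ does not tend to zero
locally in measure on $\Omega_0$. Assume this for the rest of the present
section and in the next one. Since $\int e^F\theta^n\le C$, we may pass to a
subsequence and find sets $G_j$, in a fixed compact subset of $\Omega_0$, with
\begin{equation}\label{G}
|F_j|\le C\ \text{ on }G_j,\qquad \Vol(G_j)\ge c .
\end{equation}
We always apply Theorem \ref{mp} with a fixed $\delta$ such that
$\delta\Vol(X_j)\le\frac12\Vol(G_j)$. Then $u+w\ge-C$ on a subset of $G_j$
whose $\om$-volume is bounded below. By \eqref{G}, its $\theta$-volume is also
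bounded below.

\begin{prop}\label{vol}
There is an admissible sequence $v$ such that
\[
F\le-v\ \text{ on }Y,\qquad \Ric\theta+dd^cv\ge-C\om\ \text{ on }X .
\]
\end{prop}

\begin{proof}
By \eqref{P}, \eqref{ric} and \eqref{u12},
\[
\Delta(F+u_2)\ge-A-(A+A')\tau,\qquad \Delta u_1\ge\tau-nA .
\]
So $u=F+u_2+(A+A')u_1$ is bounded and satisfies $\Delta u\ge-C$. Let $w$ be
given by Theorem \ref{mp}, and put $v=u_2+(A+A')u_1+w$. Then $F+v\le0$, and the
second inequality follows from \eqref{u12}. Finally, $v=(u+w)-F\ge-C$ on the
subset of $G_j$ described above.
\end{proof}

\section{The $W^{2,p}$ estimates}

We follow the integration scheme of \cite{CC1,CC2}, in which a twisting
function is carried as a weight; compare \cite[Theorem 1.4]{LWZ} and
\cite{PTT,PT}. Those arguments use a lower bound for the bisectional curvature
of the background metric. We have only an upper bound, so we start from the
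Chern--Lu inequality.

\begin{theorem}\label{w2p}
Let $\Omega_0$ be non-degenerate and $p_0<\infty$. After passing to a
subsequence and enlarging $Z$, the functions $\tr_\om\theta+\tr_\theta\om$ are
bounded in $L^{p_0}_{loc}(\Omega_0,\theta^n)$.
\end{theorem}

\begin{proof}
For a real $(1,1)$-form $\gamma$ on $Y$, put
\[
Q(\gamma)=\tau\tr_\om\gamma-\langle\gamma,\theta\rangle
=n(n-1)\frac{\gamma\wedge\theta\wedge\om^{n-2}}{\om^n}.
\]
Then $Q$ is non-negative on non-negative forms, $Q(\om)=(n-1)\tau$, and
$Q(\theta)\le\tau^2$. On $(1,0)$-forms, $Q$ induces a real symmetric bilinear
form with
\[
0\le Q(\alpha,\alpha):=Q(\sqrt{-1}\,\alpha\wedge\bar\alpha)\le\tau|\alpha|^2 .
\]
Since $\theta\wedge\om^{n-2}$ is closed, we have
\begin{equation}\label{ibp}
\int_Y\zeta\,Q(dd^ch)\,dV=-\int_YQ(\d\zeta,\d h)\,dV
\end{equation}
for smooth $h$ and compactly supported $\zeta$.

Put $a=A+n+3$. The Chern--Lu inequality reads
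\[
\Delta\log\tau\ge\tau^{-1}\langle\Ric\om,\theta\rangle-2\tau
=R-\tau^{-1}Q(\Ric\om)-2\tau .
\]
Using \eqref{P} and \eqref{ric}, we obtain
\begin{equation}\label{cl}
\Delta\log\tau\ge-A-a\tau+\tau^{-1}Q(dd^cF),\qquad -\Delta F\ge-A-a\tau .
\end{equation}

Fix $p\ge2$, and let $b=(p+1)a+1$. The function $u=-pF+bu_1$ is bounded above,
and $\Delta u\ge(a+1)\tau-C$. Let $w$ be given by Theorem \ref{mp}, and set
\[
v'=bu_1+w,\qquad h=-pF+v'\le0,\qquad y=e^h\tau,\qquad \ell=\log y .
\]
As in Proposition \ref{vol}, the sequence $v'$ is admissible. Moreover
$dd^cv'\ge-C\om$, so that $p\,dd^cF\ge-C\om-dd^ch$. Now \eqref{cl} gives
\begin{equation}\label{ell}
\tau-C\le\Delta\ell+\frac1{p\tau}Q(dd^ch).
\end{equation}

Let $\chi$ be a cut-off function with compact support in $Y$. We multiply
\eqref{ell} by $\chi^2y^p$ and integrate against $dV$. For the first term on
the right,
\[
\int\chi^2y^p\Delta\ell\le-(p-1)\int\chi^2y^p|\d\ell|^2+\int y^p|\d\chi|^2 .
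\]
For the second, put $\xi=(p-1)\chi\,\d\ell+2\d\chi$. Since
$y^p/\tau=y^{p-1}e^h$, equation \eqref{ibp} and completion of the square give
\begin{align*}
\int\chi^2y^{p-1}e^hQ(dd^ch)
&=-\int y^{p-1}e^h\big(Q(\chi\d h,\chi\d h)+Q(\xi,\chi\d h)\big)\\
&\le\frac14\int y^p|\xi|^2\\
&\le\frac{(p-1)^2}2\int\chi^2y^p|\d\ell|^2+2\int y^p|\d\chi|^2 .
\end{align*}
As $(p-1)^2/(2p)\le p-1$, we conclude that
\[
\int\chi^2y^p(\tau-C)\,dV\le2\int y^p|\d\chi|^2\,dV .
\]
For each $j$ the function $y$ is bounded and $Y$ is parabolic, so we can let
$\chi\to1$. Since $y\le\tau$, we get $\int y^{p+1}dV\le C\int y^pdV$. By
H\"older's inequality,
\begin{equation}\label{yp}
\int_Yy^p\,dV\le C .
\end{equation}

It remains to remove the weights. We have $F\le-v$ and $-pF\le-v'$. By
Lemma \ref{adm}, after enlarging $Z$ and passing to a subsequence, the
functions $e^F$, $e^{-F}$ and $e^{-v'}$ are bounded in
$L^r_{loc}(\Omega_0,\theta^n)$. Here $r$ may be fixed as large as we wish in
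terms of $p$. For compact $K\subset\Omega_0$, it follows from \eqref{yp} that
\[
\int_K\tau^{p/2}\theta^n\le
\Big(\int_Yy^p\,dV\Big)^{1/2}
\Big(\int_Ke^{(p^2-1)F-pv'}\theta^n\Big)^{1/2}\le C_K .
\]
Finally $\tr_\theta\om\le e^F\tau^{n-1}$, and it suffices to take $p\ge4np_0$.
\end{proof}

\section{The Laplacian estimate}\label{sec-lap}

\subsection{The interior estimate}
The next lemma is the interior estimate of Chen--Cheng \cite{CC1}. We include
the proof because the scalar curvature is not constant here.

\begin{lemma}\label{loc}
There is $p_0=p_0(n)$ with the following property. Let $g$ be a smooth K\"ahler
metric on $B_1\subset\bC^n$, and put $\cN=\tr g+\tr g^{-1}$. Suppose that
$\|\cN\|_{L^{p_0}(B_1)}\le\Lambda$ and $|R|\le\Lambda\cN$. Then
$\sup_{B_{1/2}}\cN$ and $\|g\|_{W^{2,p}(B_{1/2})}$ are bounded in terms of
$n,\Lambda,p$, for every $p<\infty$.
\end{lemma}

\begin{proof}
Suppose that a smooth function $u\ge1$ satisfies
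\begin{equation}\label{moser}
\int\chi^2|\d u^s|_g^2\,dV\le
Cs^2\int\cN^2\big(\chi^2+|d\chi|_{Euc}^2\big)u^{2s}\,dV
\end{equation}
for all $s\ge1$ and all cut-off functions $\chi$. If $p_0$ is large, H\"older's
inequality gives, in Euclidean norms,
\[
\|d(\chi u^s)\|_{L^{2-\ep}}\le
Cs\|\chi\|_{C^1}\|u^s\|_{L^{2+\ep}(\Supp\chi)},
\]
with $\ep$ so small that $W^{1,2-\ep}\subset L^{2+2\ep}$. Moser iteration and
the usual interpolation then bound $u$ on compact subsets by its $L^\gamma$
norm, for any $\gamma>0$.

Let $G=\log\det g$, so that $\Ric=-dd^cG$ and $\Delta G=-R$. The function
$u=\cosh G\le\cN^n$ satisfies $\Delta u\ge-\Lambda\cN u$, and hence
\eqref{moser}. So $G$ is locally bounded. By Caccioppoli's inequality,
$|\d G|^2$ is locally bounded in $L^1(dV)$.

The Bochner formula gives
\begin{align*}
e^{-G/2}\Delta\big(e^{G/2}|\d G|^2\big)
={}&-2\re\langle\d R,\d G\rangle-\tfrac12R|\d G|^2\\
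&+|G_{i\bar j}|^2+\big|\nabla_i\nabla_jG+\tfrac12G_iG_j\big|^2 .
\end{align*}
Differentiating $G=\log\det g$ twice gives
$\Delta\tr g\ge-|G_{i\bar j}|\tr g$. Thus, on a smaller ball,
$u=e^{G/2}|\d G|^2+\tr g+1$ satisfies
\[
\Delta u\ge-2e^{G/2}\re\langle\d R,\d G\rangle-C\cN u .
\]
Multiply by $\chi^2u^{2s-1}$ and integrate the term with $\d R$ by parts. Its
absolute value is at most
\[
C\int|R|\Big(\chi|\d\chi|u^{2s-\frac12}+s\chi^2u^{2s-\frac32}|\d u|
+\chi^2(1+|R|)u^{2s}\Big)dV .
\]
By the Cauchy--Schwarz inequality $u$ satisfies \eqref{moser}, so it is locally
bounded.

Hence $g$ is uniformly equivalent to the Euclidean metric, and $G$ is
Lipschitz. By \cite{Wa}, $g$ is bounded in $C^\alpha_{loc}$. The equation
$\Delta G=-R$ then bounds $G$ in $W^{2,p}_{loc}$. Differentiating
$\log\det g=G$ gives the same bound for $g$.
\end{proof}

\begin{theorem}\label{alt}
Assume \eqref{P}, and let $\Omega_0$ be non-degenerate. After passing to a
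subsequence and enlarging $Z$, the metrics $\iota_j^*\om_j$ converge on
$\Omega_0$ to a K\"ahler metric $\om_\infty$, as in Theorem \ref{main}(ii). The
limit has finite volume and is parabolic.
\end{theorem}

\begin{proof}
The convergence follows from Theorem \ref{w2p} and Lemma \ref{loc}. For cscK
metrics it is smooth by bootstrapping. For extremal metrics, the holomorphic
vector fields $\xi^i=g^{i\bar j}R_{\bar j}$ are locally bounded as
distributions, hence in $C^\infty$. We then bootstrap with the additional
equation $R_{\bar j}=g_{i\bar j}\xi^i$.

The volume of $\Omega_0$ and the integral
$\int_{\Omega_0}\pi^*\theta_0\wedge\om_\infty^{n-1}$ are finite, because the
corresponding integrals over $X_j$ are bounded. Let $Z=\{P=0\}$, with
$|P|\le1$ in the Fubini--Study norm, and put $\psi=\pi^*\log|P|^2$. Then
$-\psi$ is an exhaustion function of $\Omega_0$, and $\Delta\psi\in L^1$. The
functions $\chi_M=(1+\psi/M)_+$ have compact support and tend to $1$ locally
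uniformly. Moreover
\[
\int|\d\chi_M|^2=-M^{-1}\int\chi_M\Delta\psi\le C/M . \qedhere
\]
\end{proof}

A component $W$ of multiplicity one contains, after $Z$ is enlarged, a
component of $\Omega$ as a Zariski open subset. So Theorem \ref{intro-alt}
follows.

\subsection{The partial $C^0$-estimate}

\begin{prop}\label{c0}
In Theorem \ref{alt}, suppose that $\om_j$ is the curvature form of a Hermitian
line bundle $L_j$. Then the conclusion of Theorem \ref{main}(iv) holds for
every compact $K\subset\Omega_0$.
\end{prop}

\begin{proof}
We construct peak sections as in \cite{Ti1}, with Proposition \ref{vol} in
place of a Ricci bound. Recall that $e^{-v}$ is bounded in
$L^1_{loc}(\Omega_0)$.

Around $x\in K$, choose a coordinate ball of fixed size and a holomorphic frame
$\mathbf e$ of $L_j$ with $|\mathbf e|^2=e^{-\phi}$ and
$c|z|^2\le\phi\le C|z|^2$. Let $\chi$ be a cut-off function equal to $1$ near
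$x$, and let $\lambda\in\{1,z_1,\dots,z_n\}$. The volume form $e^{-v}\theta^n$
defines a metric on $kL_j-K_{X_j}$ with curvature at least $(k-C)\om$. By the
H\"ormander--Demailly theorem \cite{De1}, we can solve
$\dbar\sigma=\dbar(\chi\lambda\mathbf e^k)$ with
\[
\int|\sigma|^2dV\le\int|\sigma|^2e^{-v}\theta^n\le Ce^{-c_1k}.
\]

Put $s_\lambda=\chi\lambda\mathbf e^k-\sigma$. On a fixed smaller ball $B'$,
where $\phi<c_1/2$, the holomorphic functions $s_\lambda/\mathbf e^k-\lambda$
are exponentially small in $k$. Also $\|s_1\|_{L^2}^2$ is comparable to
$k^{-n}$. This gives the lower bound for the Bergman density. It also shows
that the ratios $s_{z_i}/s_1$ are coordinates near $x$, uniformly in $j$ and in
large $k$.

By the mean value inequality on balls of radius $k^{-1/2}$, the Bergman density
is at most $Ck^n$ near $K$, and $|s_1|$ is exponentially small on $K$ outside
any fixed neighbourhood of $x$. So for large fixed $k$, the Kodaira maps
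subconverge near $K$ to a map which separates points and tangent vectors.
\end{proof}

\section{The twisted K\"ahler--Einstein metrics}

We now consider a sequence in $\cK(n,A)$. Recall that $K_X+(n+2)L$ is ample
\cite{La}. We also use the effective Matsusaka theorem \cite{De2}: if $B$ is
nef, then $mL-B$ is very ample for all $m$ beyond a bound depending only on
$n$, $L^n$, $B\cdot L^{n-1}$ and $K_X\cdot L^{n-1}$. Taking $B=K_X+(n+2)L$, we
see that $CL-K_X$ is ample for a uniform $C$.

\begin{defn}
A \emph{piece} of a subsequence is a limit $(\Omega_0,\om_\infty,\iota_j)$
given by Theorem \ref{alt}, for some embeddings $X_j\subset\bP^N$ satisfying
\eqref{P}.
\end{defn}

\begin{prop}\label{piece}
Let $E_j$ be non-collapsed, with $\Vol(E_j)\ge c_0>0$. Then some subsequence
has a piece containing a compact set $K$ with
$\liminf_j\Vol(E_j\cap\iota_j(K))>0$.
\end{prop}

We begin by constructing an auxiliary metric.

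\begin{lemma}\label{tke}
Let $m\ge2n+5$ be an integer and $t=1/m$. There is a smooth K\"ahler metric
$\ho\in2\pi c_1(L+tK_X)$ with $\Ric\ho\ge-m\ho$, such that
$f=\log(\ho^n/\om^n)$ satisfies
\[
f\le(A+2)t,\qquad \Vol\{f<-1\}\le C(n,A)\,t .
\]
\end{lemma}

\begin{proof}
Choose $\eta$ with $|\eta|\le t^2$ such that $\om'=\om+dd^c\eta$ is a smooth
K\"ahler form. As $L+tK_X$ is ample, the Aubin--Yau theorem gives $\ho$ with
\[
\ho+t\Ric\ho=\om' .
\]
The Ricci bound is immediate. On $Y$ the equation reads
\[
\ho=\om-t\Ric\om+dd^c(tf+\eta).
\]
The function $tf+\eta$ tends to $-\infty$ along $D$. At its maximum point,
\[
ne^{f/n}\le\tr_\om\ho\le n+tA ,
\]
so $f\le tA$ there. Hence $f\le(A+2)t$ everywhere.

Since $L+tK_X-(1-(n+2)t)L$ is ample,
\[
\int e^f\,dV\ge\big(1-(n+2)t\big)^n\Vol(X).
\]
Thus the non-negative function $e^{(A+2)t}-e^f$ has integral at most $Ct$. It
is at least $1/2$ where $f<-1$.
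\end{proof}

\begin{proof}[Proof of Proposition \ref{piece}]
Fix $m$ so large that $\Vol\{f<-1\}\le c_0/2$, and replace $E_j$ by
$E_j\cap\{f\ge-1\}$. Then $\om^n$ and $\ho^n$ are uniformly comparable on
$E_j$. Denote by $\hat B$ the balls of $\ho$.

\emph{Step 1: a unit ball of $\ho$ contains a definite part of $E_j$.}
Let $\{x_i\}$ be a maximal $1$-separated set for $\ho$. Choose functions
$0\le\chi_i\le1$ which are $1$-Lipschitz for $\ho$, equal $1$ on
$\hat B(x_i,1)$, and vanish outside $\hat B(x_i,2)$. By the Bishop--Gromov
inequality these balls have bounded overlap. Therefore
\[
\sum_i\int\chi_i^2\,dV\le C,\qquad
\sum_i\int|\d\chi_i|^2\,dV\le C\int\ho\wedge\om^{n-1}\le C .
\]
Partition $E=E_j$ into Borel sets $E^i\subset\hat B(x_i,1)$. Let $P_s$ be the
heat semigroup of $\om$, and let $\Lambda_s$ be a bound for $H(x,x,2s)$ on $E$.
By the spectral theorem and the Cauchy--Schwarz inequality,
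\[
\|\chi_i-P_s\chi_i\|_{L^2}^2\le s\|\d\chi_i\|_{L^2}^2,\qquad
(P_s\chi_i)^2\le\Lambda_s\|\chi_i\|_{L^2}^2\ \text{ on }E .
\]
Consequently
\[
\frac{c_0}2\le\sum_i\int_{E^i}\chi_i^2\,dV
\le Cs+C\Lambda_s\max_i\Vol(E^i).
\]
Fix $s$ small. By \eqref{nc}, some $E^i$ has volume at least $c$, for $\om$ and
hence also for $\ho$.

\emph{Step 2: a holomorphic chart contains a definite part of $E_j$.}
Take as base points the centres of the balls just found. A subsequence of
$(X_j,\ho_j)$ has a non-collapsed pointed Gromov--Hausdorff limit. By
Cheeger--Colding \cite{ChCo}, the volume measures converge to a multiple of the
Hausdorff measure, and almost every point has tangent cone $\mathbb R^{2n}$.
The restrictions of $\ho_j^n$ to $E_j$ subconverge to a non-zero measure
dominated by this limit. Choose a point with Euclidean tangent cone in its
support, and points $x_j\in X_j$ converging to it.

We use the following theorem of Liu--Sz\'ekelyhidi \cite[Theorem 1.4]{LS}.
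Given $\ep>0$, there is $\delta>0$ with this property. Suppose that a K\"ahler
metric has $\Ric>-\delta$, and that a relatively compact ball
$B(x,\delta^{-1})$ is $\delta$-close to a Euclidean ball in the
Gromov--Hausdorff distance. Then $B(x,1)$ has a holomorphic chart which is an
$\ep$-Gromov--Hausdorff approximation to its image. Moreover the metric has a
potential there which is $\ep$-close to $d(x,\cdot)^2$.

Apply this at $x_j$, at a small fixed scale. By the Cheng--Yau estimate, the
coordinate functions have bounded gradient on a smaller ball. Rescaling them,
we get holomorphic embeddings of the unit ball $B\subset\bC^n$ in $X_j$ such
that, on $B$,
\begin{equation}\label{chart}
\ho=dd^c\phi\ge c\,dd^c|z|^2,\qquad |\phi|\le C,\qquad
\int_{E_j\cap B_{1/2}}\ho^n\ge c .
\end{equation}

We claim that the measures $\ho_j^n$ are uniformly integrable on $B_{1/2}$,
after passing to a subsequence. Write $\ho^n=e^{-u}(dd^c|z|^2)^n$. Then
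$u+m\phi$ is plurisubharmonic by the Ricci bound, it is bounded above by
\eqref{chart}, and $\int_Be^{-u-m\phi}\le C$. So it subconverges in $L^1_{loc}$
to a plurisubharmonic function $u_\infty$ with $e^{-u_\infty}\in L^1$. By
Berndtsson's openness theorem \cite{Bo}, $e^{-u_\infty}$ is locally in
$L^{1+\ep}$ for some $\ep>0$. Then \cite{DK} gives
$e^{-u-m\phi}\to e^{-u_\infty}$ in $L^1_{loc}$, and the claim follows.

\emph{Step 3: the chart lies in a non-degenerate component.}
The bundle $M=K_X+mL$ has a metric with curvature $m\ho$, and a frame on $B$
with weight $e^{-m\phi}$. Fix a large integer $k$, independent of $j$, and put
$\mathcal L=K_X+kM$. By Matsusaka's theorem and Castelnuovo--Mumford
regularity, $\mathcal L$ is very ample \cite{La}. Both $\mathcal L-L$ and
$CL-\mathcal L$ are ample. So, after passing to a subsequence, the embeddings
defined by $\mathcal L$ land in a fixed $\bP^N$ and satisfy \eqref{P}. We
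choose them by bases which are orthonormal for the natural $L^2$ norm on
$kM$-valued holomorphic $n$-forms.

Let $\chi\in C_c^\infty(B)$ equal $1$ near $0$. By \eqref{chart}, we may choose
$k$ so that
\[
km\ho+(n+1)\,dd^c(\chi\log|z|^2)\ge\ho .
\]
The H\"ormander--Demailly theorem, with the additional weight
$(n+1)\chi\log|z|^2$, then produces sections of $\mathcal L$ with any
prescribed $1$-jet at $0$ and with uniformly bounded norm. The basis sections
are bounded in $L^2(B)$. Hence they subconverge on $B$ to holomorphic functions
which generate $1$-jets at $0$.

Outside their common zeros, these functions define a map to $X_\infty$ which is
an immersion at $0$. Now apply Lemma \ref{cover}. Since $\pi$ is finite on
$X_\infty$, there is a proper analytic subset $S\subset B$ outside which the
composite map to $\bP^n$ is defined, has rank $n$, and avoids $Z$. It follows
that the maps $\iota_j^{-1}$ subconverge on $B\setminus S$ to a local
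biholomorphism into $\Omega$. It is injective by Hurwitz's theorem. As
$B\setminus S$ is connected, the image lies in a single component $\Omega_0$.

On $B$ we have $\om^n\ge c\,\ho^n\ge c\,(dd^c|z|^2)^n$. Thus $\Omega_0$ is
non-degenerate, and Theorem \ref{alt} makes it a piece, after $Z$ and $S$ are
enlarged. By \eqref{chart} and uniform integrability, a fixed compact subset of
$B\setminus S$ meets $E_j$ in a set of volume at least $c$. For large $j$, this
compact subset is contained in $\iota_j(K)$ for a fixed compact
$K\subset\Omega_0$.
\end{proof}

\section{The compactness}

We first show that a piece which contributes new volume does not meet an old
one.

\begin{lemma}\label{disj}
Let $(U,\iota_j)$ and $(U',\iota'_j)$ be pieces of the same subsequence.
Suppose that there are a compact $K'_0\subset U'$ and $c>0$ such that
\[
\liminf_j\Vol\big(\iota'_j(K'_0)\setminus\iota_j(K)\big)\ge c
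\]
for every compact $K\subset U$. Then $\iota_j(K)\cap\iota'_j(K')=\emptyset$ for
all compact $K\subset U$, $K'\subset U'$ and all large $j$.
\end{lemma}

\begin{proof}
Suppose that the images meet for infinitely many $j$. The geometry is uniformly
bounded near them. So, after enlarging $K$ and $K'$, their intersection has
volume at least $c'>0$. Fix a connected smooth domain $V\Subset U'$ containing
$K'\cup K'_0$.

Since $U$ is parabolic, it carries a compactly supported function $\chi$ with
$\chi\ge1/2$ on $K$ and arbitrarily small energy. Transplant $\chi$ to $X_j$ by
$\iota_j$, extend it by zero, and pull it back to $V$ by $\iota'_j$. For large
$j$ the result has arbitrarily small energy. It is at least $1/2$ on a set of
volume $c'$, and it vanishes on a set of volume $c/2$. This contradicts the
Poincar\'e inequality on $V$.
\end{proof}

We call two pieces \emph{disjoint} if the conclusion of the lemma holds.

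\begin{proof}[Proof of Theorem \ref{main}]
We choose pieces $U_1,U_2,\dots$ along nested subsequences. At stage $l$,
consider all pieces of all further subsequences which are disjoint from
$U_1,\dots,U_{l-1}$. If there are none, stop. Otherwise choose one whose volume
is at least half the supremum of their volumes. Finally pass to the diagonal
subsequence, and let $U$ be the disjoint union of the $U_l$. Then
$\sum_l\Vol(U_l)\le C$.

Assertions (i) and (ii) follow from Lemma \ref{cover} and Theorem \ref{alt}.
Assertion (iv) follows from Proposition \ref{c0}, since the peak sections
constructed there are exponentially small on compact subsets of the other
pieces as well. The converse statement in (iii) is the interior estimate for
the heat equation, applied to $H_j(x,\cdot,\cdot)$, which has mass at most $1$.

Suppose that the first statement in (iii) fails for some $E_j$ and $\ep$. Along
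a subsequence, we can then find compact sets $K_j$ exhausting $U$ such that
$E'_j=E_j\setminus\iota_j(K_j)$ has volume at least $\ep/2$. Apply
Proposition \ref{piece} to $E'_j$. By Lemma \ref{disj}, the resulting piece
$U'$ is disjoint from every $U_l$. So the construction did not stop, and
$\Vol(U')\le2\Vol(U_l)$ for all $l$. This is impossible, as $\Vol(U_l)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sob}]
The volume of $X_j$ is at least $(2\pi)^n$, and we may assume that it is
constant. Put $\nu=q/(q-1)$. It is standard \cite{SC} that \eqref{sob} implies,
for $s,r\le1$,
\[
H_j(x,x,s)\le Cs^{-\nu},\qquad \Vol B(x,r)\ge cr^{2\nu}.
\]
Hence $E_j=Y_j$ is non-collapsed, and Theorem \ref{main}(iii) gives
$\Vol(U)=\Vol(X_j)$. If $U$ had two components, the parabolic cut-off functions
of one of them would violate \eqref{sob}.

The volume bound for balls gives Gromov--Hausdorff precompactness. The maps
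$\iota_j$ send small balls of $U$ almost isometrically onto balls of $X_j$. So
they subconverge to an open, injective, locally isometric map from $U$ to the
limit space. Its image has full measure for the limit of the volume measures.
Every ball has positive measure, so the image is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-stable}]
Shrink the disc, and embed the family in $\bP^N$ by a fixed multiple of the
relative canonical bundle. We know that $CL_j-K_{X_{t_j}}$ is ample. In
particular $L_j\cdot K_{X_{t_j}}^{n-1}$ is bounded. By the effective Matsusaka
theorem, $CK_{X_{t_j}}-L_j$ is ample as well. Thus \eqref{P} holds. The limit
cycle is $X_0$, which is reduced.

Let $\om_{KE}$ be the K\"ahler--Einstein metric on $X_{t_j}$ with
$\Ric\om_{KE}=-\om_{KE}$. Then
\[
\Delta\log(\om_{KE}^n/\om^n)=\tr_\om\om_{KE}+R ,
\]
and the maximum principle gives $\om_{KE}^n\le(A/n)^n\om^n$. The volume forms
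$\om_{KE}^n$ are bounded below, uniformly in $j$, near the general point of
every component of $X_0$ \cite{SSW,DGG}. So alternative (a) of
Theorem \ref{intro-alt} fails on every component.
\end{proof}

\begin{rem}
Suppose that a Calabi flow on a polarised manifold exists for all time and has
bounded scalar curvature. Since the Calabi energy decreases, there are times
$t_j\to\infty$ with $\int|\dbar\nabla^{1,0}R|^2\,dV\to0$. Apply
Theorem \ref{main} to these metrics. By (ii), the limit satisfies
$\dbar\nabla^{1,0}R=0$ in the sense of distributions, so it is smooth. Thus the
non-collapsed part of the flow subconverges to a union of quasi-projective
extremal manifolds. This agrees with the picture proposed by
Donaldson \cite{Do}.
\end{rem}

\end{document}
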